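\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\mcV}{\mathcal{V}}
\newcommand{\mcQ}{\mathcal{Q}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dm}{\,d\hat m}

\title{Large Time Behavior of Plasmas without Spherical Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the three-dimensional repulsive Vlasov--Poisson system with arbitrary compactly supported $C^1$ data. We prove that all particle velocities converge at an algebraic rate and that the supremum of the charge density decays algebraically, where only logarithmic rates were known. Next, we consider the exact asymptotics known for spherically symmetric or small solutions: $t^{-3}$ decay of the density, $t^{-2}$ decay of the field, convergence of the spatial average, and modified scattering. We show that they hold for every solution outside a compact set of limiting velocities of Hausdorff dimension less than two. Finally, for axisymmetric data this set lies on the axis and carries no charge. Hence every axisymmetric solution, however large, undergoes modified scattering in $L^p$ for $1\le p<\infty$.
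\end{abstract}

\section{Introduction}

A collisionless plasma of identical charges is described, in the electrostatic regime, by the Vlasov--Poisson system
\begin{equation}\tag{VP}\label{VP}
\left\{\begin{aligned}
&\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\\
&\rho(t,x)=\int_{\R^3}f(t,x,v)\,dv,\qquad E(t,x)=\int_{\R^3}\frac{x-y}{|x-y|^3}\rho(t,y)\,dy.
\end{aligned}\right.
\end{equation}
Here $f$ is the particle distribution, $\rho$ is the charge density, and $E$ is the electric field. We prescribe $f(0)=f_0$, where $f_0\in C^1_c(\R^6)$ is nonnegative. There is a unique global classical solution \cite{LP,Pfaf,Schaeffer}, and it is constant along the characteristics
$$\dot\mcX(t)=\mcV(t),\qquad \dot\mcV(t)=E(t,\mcX(t)).$$
A characteristic that starts in the support of $f_0$ will be called a \emph{particle}. Sets of particles are measured by $dm=f_0\,dx\,dv$.

One expects that $\|\rho(t)\|_\infty\le Ct^{-3}$ and $\|E(t)\|_\infty\le Ct^{-2}$ for all such data (see \cite{ReinSurvey}). These rates are known for small data \cite{BD}, along with modified scattering \cite{CK,IPWW,FOPW}. For spherically symmetric data of any size, Pankavich \cite{Pan}, building on Horst \cite{Horst}, obtained the sharp rates and the limiting velocities. He also obtained the limit of the spatial average when the angular momenta stay away from zero. Modified scattering for large data was derived in \cite{Pan2} under the assumption that the field decays fast enough, which is true in spherical symmetry.

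Much less is known without symmetry. Illner and Rein \cite{IR} and Perthame \cite{Perthame} proved that the potential energy decays like $t^{-1}$. A series of works, including \cite{Rein98,ChenLi,WangGrowth}, then lowered the possible growth rate of the velocity support. The strongest result we know of is the recent theorem of Wang \cite{Wang}, according to which the velocity support is bounded and
$$\sup_{\operatorname{supp}f(t)}\Big|v-\frac x{1+t}\Big|\le C\big(1+\ln(1+t)\big)^{-3/2}.$$
By the usual interpolation, this gives $\|\rho(t)\|_\infty\le C(\ln t)^{-9/2}$ and $\|E(t)\|_\infty\le Ct^{-1/3}(\ln t)^{-2}$ for large $t$. Our first result replaces the logarithms by powers.

\begin{theorem}\label{T1}
There is $C>0$ such that for $t\ge1$
$$\sup_{\operatorname{supp}f(t)}\Big|v-\frac xt\Big|\le Ct^{-1/30},\qquad \|\rho(t)\|_\infty\le Ct^{-1/10},\qquad \|E(t)\|_\infty\le Ct^{-2/5}.$$
Every particle has a limiting velocity $\mcV_\infty$, which depends continuously on its initial point, and
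$$|\mcV(t)-\mcV_\infty|+|t^{-1}\mcX(t)-\mcV_\infty|\le Ct^{-1/30}.$$
\end{theorem}

Let $\mu_\infty$ be the image of $m$ under $\mcV_\infty$, and put
$$E_\infty(v)=\int\frac{v-v'}{|v-v'|^3}\,d\mu_\infty(v'),\qquad f^\sharp(t,x,v)=f\big(t,\,x+tv-E_\infty(v)\ln t,\,v\big).$$
The main result states that the exact behavior of symmetric solutions is shared by all solutions, away from a small set of velocities.

\begin{theorem}\label{T2}
There is a compact set $\Sigma\subset\R^3$ of Hausdorff dimension at most $1.99$ with the following properties. On $\Omega=\R^3\setminus\Sigma$ the field $E_\infty$ is continuous and $\mu_\infty$ has a continuous density $\rho_\infty$. There is a continuous function $f_\infty$ on $\R^3\times\Omega$ such that, as $t\to\infty$,
\begin{gather*}
t^3\rho(t,tv)\to\rho_\infty(v),\qquad t^2E(t,tv)\to E_\infty(v),\\
\int f(t,x,v)\,dx\to\rho_\infty(v),\qquad f^\sharp(t,x,v)\to f_\infty(x,v),
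\end{gather*}
uniformly for $x\in\R^3$ and $v$ in compact subsets of $\Omega$. Particles with $\mcV_\infty$ in a compact subset of $\Omega$ satisfy, uniformly,
$$\mcV(t)=\mcV_\infty+\mathcal O(t^{-1}\ln t),\qquad \mcX(t)=t\mcV_\infty-E_\infty(\mcV_\infty)\ln t+\mathcal O(1).$$
If $\mu_\infty(\Sigma)=0$, or equivalently if $\mu_\infty$ is absolutely continuous, then $f^\sharp(t)\to f_\infty$ in $L^p(\R^6)$ for every $p\in[1,\infty)$.
\end{theorem}

Finally, one rotational symmetry is enough to capture all of the charge. No condition on the angular momentum is needed.

\begin{theorem}\label{T3}
Assume $f_0(Ox,Ov)=f_0(x,v)$ for every rotation $O$ about the third axis. Then $\Sigma$ is contained in that axis and $\mu_\infty(\Sigma)=0$. Hence $f^\sharp(t)\to f_\infty$ in $L^p(\R^6)$ for every $p\in[1,\infty)$. Moreover, $f_\infty$ has the same mass and the same distribution of $x_1v_2-x_2v_1$ as $f_0$, and $\frac12\iint|v|^2f_\infty\,dx\,dv$ equals the total energy of the solution.
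\end{theorem}

These theorems do not settle the full conjecture. The set $\Sigma$ defined in Section \ref{exceptional} is empty exactly when $\|E(t)\|_\infty\le Ct^{-2}$, and we do not know whether this is always so. Without symmetry, we also cannot exclude that $\Sigma$ carries some, or even all, of the charge. The exponents in Theorem \ref{T1} and the number $1.99$ are not expected to be optimal. The relativistic system, which is also studied in \cite{Pan}, is not treated here.

The main new ingredient is in Section \ref{slow}. The energy of the slow particles travels at a finite speed, so a fast particle overtakes each portion of it only once, however often the slow particles exchange energy. To see this, we spread the energy of each pair along the segment joining it, as Irving and Kirkwood \cite{IK} and Serre \cite{Serre} do for the stress. Several other tools are borrowed. Estimating the force through passage times goes back to \cite{Pfaf,Schaeffer}, and the logarithmic multiplier and the accompanying use of the Cauchy--Schwarz inequality come from \cite{Wang}. Serre's compensated integrability was applied to a portion of the plasma in \cite{Wang,Kat}. Section \ref{exceptional} is modeled on the partial regularity theory of \cite{CKN} and on De Giorgi's iteration, and Section \ref{limits} localizes ideas from \cite{IPWW,Pan2}. We do not rely on any theorem from \cite{Wang} or \cite{Kat}.

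The three theorems are assembled from a sequence of lemmas in the last section. Throughout, $C$ denotes a positive constant whose value may vary, and fixed constants carry a subscript.

\section{Pseudo-Conformal Variables}\label{variables}

As in \cite{FOPW}, for $t\ge1$ we use the variables $s=1/t$, $q=x/t$, $p=x-tv$. The map $(x,v)\mapsto(q,p)$ preserves volume. Write
$$\gamma(s,q,p)=f(t,x,v),\qquad \mu(s,q)=\int\gamma\,dp=t^3\rho(t,tq),\qquad F(s,q)=t^2E(t,tq).$$
Then $F=(q/|q|^3)*\mu$, and the characteristics satisfy
\begin{equation}\label{char}
\frac{d\mcQ}{ds}=\mcP,\qquad \frac{d\mcP}{ds}=\frac1sF(s,\mcQ),\qquad \mcV=\mcQ-s\mcP.
\end{equation}
The left side of the next inequality has derivative $\iint|p|^2\gamma\ge0$, which gives the estimate of \cite{IR,Perthame}:
\begin{equation}\label{IR}
s\iint|p|^2\gamma\,dq\,dp+\iint\frac{\mu(s,q)\mu(s,q')}{|q-q'|}\,dq\,dq'\le C,\qquad 0<s\le1.
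\end{equation}
Rein \cite{Rein98} proved that $|\mcV(t)|\le C(1+t)^{2/3}$ for all particles, so
\begin{equation}\label{rough}
|\mcQ(s)|+s|\mcP(s)|\le Cs^{-2/3}.
\end{equation}
We will also use the standard interpolation inequalities
\begin{equation}\label{interp1}
\int\varphi\,dw\le C\Big(\int|w|^k\varphi\,dw\Big)^{\frac3{k+3}},\qquad \int|w|^{-2}\varphi\,dw\le C\Big(\int\varphi\,dw\Big)^{\frac13}
\end{equation}
for $0\le\varphi\le\|f_0\|_\infty$ on $\R^3$ and $k=2,3$, as well as
\begin{equation}\label{interp2}
\big\||\cdot|^{-2}*\varphi\big\|_\infty\le C\|\varphi\|_r^{r/3}\|\varphi\|_\infty^{1-r/3},\qquad r=1,2.
\end{equation}

For $n\ge1$ let $\sigma=2^{-n}$ and $J_n=[\sigma,2\sigma]$. Given a center $\xi_0\in\R^3$, we rescale by
$$\tau=s/\sigma\in J:=[1,2],\qquad y=\sigma^{-2/3}(q-\xi_0),\qquad w=\sigma^{1/3}p,\qquad g(\tau,y,w)=\gamma(s,q,p).$$
Then $g\le\|f_0\|_\infty$, and the measure $g\,dy\,dw$ corresponds to the measure $\hat m=m/\sigma$ on particles. With $\varrho=\int g\,dw$, the equations of motion become
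$$\dot y=w,\qquad \dot w=\tau^{-1}G(\tau,y),\qquad G=\frac{y}{|y|^3}*\varrho=\sigma^{1/3}F,\qquad |G|\le\bar G:=|\cdot|^{-2}*\varrho.$$
Fix $N=1000$. Given $R\ge1$, let $B_j=\{|y|\le jR\}$ and $\Phi(z)=\big(|z|^{-1}-(2R)^{-1}\big)_+$, and define the local energy
$$e_j(\tau)=\int_{B_j}\!\int(1+|w|^2)g\,dw\,dy+\iint_{B_j\times B_j}\Phi(y-y')\varrho(\tau,y)\varrho(\tau,y')\,dy\,dy'.$$
We call $(R,\Lambda)$ \emph{admissible} on $J_n$ if $1\le R\le\Lambda^3$ and the following hold:
\begin{itemize}
\item[(H1)] every particle that meets $B_N$ during $J$ has $|w|\le R$ throughout $J$;
\item[(H2)] $\int_{|y-y'|\ge R}|y-y'|^{-2}\varrho(\tau,y')\,dy'\le1$ for $y\in B_N$ and $\tau\in J$;
\item[(H3)] $\int_Je_N(\tau)\,d\tau\le\Lambda^2$.
\end{itemize}
By (H1), a particle that meets $B_j$, with $j<N$, stays in $B_{j+1}$, and $\varrho\le CR^3$ on $B_N$. To verify (H3), we use the measure $\nu_n$ on $\R^3$ with density
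$$\frac1\sigma\int_{J_n}\Big(\mu+\sigma\int|p|^2\gamma\,dp+\mu\,(|\cdot|^{-1}*\mu)\Big)\,ds.$$
By \eqref{IR} and a change of variables,
\begin{equation}\label{nun}
\nu_n(\R^3)\le C,\qquad \int_Je_N\,d\tau\le\sigma^{-4/3}\nu_n\big(B(\xi_0,N\sigma^{2/3}R)\big).
\end{equation}

In the next two sections $(R,\Lambda)$ is admissible and $\Lambda$ is large. There, all constants and the required size of $\Lambda$ depend only on $\|f_0\|_\infty$. We write $L=\ln\Lambda$ and $h=R^{-3}$, and set
$$a_j(\tau,\lambda)=\int_{B_j}\!\int_{|w|\ge\lambda}\bar G\,g\,dw\,dy,\qquad \mcA_j(\lambda)=\int_Ja_j(\tau,\l ambda)\,d\tau .$$
Thus $\mcA_j(\lambda)$ bounds the total impulse received in $B_j$ at speeds above $\lambda$.

\section{Estimates on the Energy of Slow Particles}\label{slow}

We first show that the energy of particles with speed $\mathcal O(\lambda)$ spreads with speed $\mathcal O(\lambda)$, up to an exchange with faster particles. Primes refer to a second particle, and $z=y-y'$. Let $\chi=\chi_0(|w|/\lambda)$, where $\chi_0$ is smooth, takes values in $[0,1]$, equals $1$ on $[0,2]$ and vanishes on $[3,\infty)$. For a function $\psi(\tau,y)$, let $\bar\psi$ be its average over the segment $[y,y']$, and define
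$$\mcE[\psi](\tau)=\int\chi|w|^2\psi(\tau,y)\dm+\frac1\tau\iint\chi\chi'\,\Phi(z)\,\bar\psi\dm\dm'.$$
This functional is linear in $\psi$, and nonnegative when $\psi\ge0$.

\begin{lemma}\label{Lflux}
For all $\tau\in J$,
\begin{equation}\label{supE}
e_{N-4}(\tau)\le C\Lambda^2,\qquad \|\varrho(\tau)\|_{L^{5/3}(B_{N-4})}\le C\Lambda^{6/5}.
\end{equation}
Let $\lambda\ge\Lambda^{2/3}$ and $j\le N-8$. If $\psi$ is Lipschitz, is $C^1$ in $y$, and is supported in $B_j$, then for almost every $\tau$
\begin{equation}\label{flux}
\Big|\frac d{d\tau}\mcE[\psi]-\mcE[\partial_\tau\psi]\Big|\le15\lambda\,\mcE[|\nabla\psi|]+C\|\psi(\tau)\|_\infty\big(\Lambda^2+\lambda\,a_{j+2}(\tau,\lambda)\big).
\end{equation}
\end{lemma}

\begin{proof}
At first let $\lambda\ge1$ and $j\le N-2$. We differentiate $\mcE[\psi]$ along characteristics. All integrals converge because $\varrho$ is bounded, and only pairs with $y,y'\in B_{j+2}$ contribute.

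When the derivative falls on $\psi$ or $\bar\psi$, we obtain $\mcE[\partial_\tau\psi]$ and a term bounded by $3\lambda\mcE[|\nabla\psi|]$, since each point of the segment moves with speed at most $3\lambda$.

Next, write $G=-\int\nabla\Phi(z)\dm'+G_0$, where $|G_0|\le1$ on $B_N$ by (H2). Since $\nabla\Phi$ is odd and $\bar\psi$ is symmetric, the terms in which the derivative falls on $|w|^2$ or on $\Phi(z)$ add up to $2/\tau$ times
$$\iint\chi\chi'\,w\cdot\nabla\Phi(z)\big(\bar\psi-\psi(y)\big)-\iint\chi(1-\chi')\psi(y)\,w\cdot\nabla\Phi(z)+\int\chi\psi\,w\cdot G_0.$$
For $|z|\le R$ we have $|z|^{-1}\le2\Phi(z)$, and always $|\bar\psi-\psi(y)|\le|z|\,\overline{|\nabla\psi|}$. So these pairs contribute at most $12\lambda\mcE[|\nabla\psi|]$ through the first integral. By (H2), the rest of the first integral is at most $C\|\psi\|_\infty e_{j+2}$, and so is the third integral. In the second integral $|w|\le3\lambda$ and $|w'|>2\lambda$, and we integrate over the unprimed particle first.

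Finally, $|\dot\chi|\le C\lambda^{-1}\bar G\,\one_{\{2\lambda<|w|\le3\lambda\}}$, and the derivative of $1/\tau$ contributes at most $\|\psi\|_\infty e_{j+2}$. Altogether, the left side of \eqref{flux} is at most
\begin{equation}\label{flux0}
15\lambda\mcE[|\nabla\psi|]+C\|\psi\|_\infty\Big(e_{j+2}+\frac1\lambda\int_{B_{j+2}}\!\int_{|w|>2\lambda}(\lambda^2+\Phi*\varrho)\,\bar G\,g\,dw\,dy\Big).
\end{equation}

Now take $\lambda=R$, so that $\chi=1$ in $B_N$ and the last integral vanishes. Let $\psi=\omega(y)$ be a cutoff equal to $1$ on $B_{N-4}$, supported in $B_{N-3}$, with $|\nabla\omega|\le C/R$. Then $\mcE[\omega]+|\frac d{d\tau}\mcE[\omega]|\le Ce_N$, and (H3) gives $\mcE[\omega]\le C\Lambda^2$ on $J$. The mass in $B_{N-1}$ is always at most $\Lambda^2$, because those particles stay in $B_N$. This proves the first bound in \eqref{supE}, and the second follows from \eqref{interp1}.

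Splitting the convolution at a suitable radius, we find on $B_{N-6}$
$$\Phi*\varrho\le C\|\varrho\|_{L^{5/3}(B_{N-4})}^{5/6}\|\varrho\|_{L^1(B_{N-4})}^{1/6}\le C\Lambda^{4/3}.$$
For $\lambda\ge\Lambda^{2/3}$ this is at most $C\lambda^2$, and \eqref{flux0} reduces to \eqref{flux}.
\end{proof}

We apply this to a function $\psi$ that moves with a fast particle. Let $\Theta(a)=\operatorname{sgn}(a)\ln(1+|a|/h)$. Then $\Theta'(a)=(h+|a|)^{-1}$, and $|\Theta(a)|\le CL$ for $|a|\le2NR$.

\begin{lemma}\label{Lpass}
Let $\lambda\ge\Lambda^{2/3}$ and $j\le N-11$, and let $(Y,W)$ be a particle that meets $B_j$ during $J$. Let $I=[\tau_1,\tau_2]\subset J$, let $\mathbf n$ be a unit vector, and let $\zeta:I\to[0,1]$ be Lipschitz with $W\cdot\mathbf n\ge30\lambda$ wherever $\zeta>0$. Then
\begin{multline*}
\int_I\zeta\,(W\cdot\mathbf n)\int_{|w'|\le2\lambda,\ |Y-y'|\le R}\frac{|w'|^2}{h+|Y-y'|}\dm'\,d\tau\\
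\le CL\Lambda^2\Big(\zeta(\tau_1)+\zeta(\tau_2)+\int_I|\dot\zeta|\,d\tau\Big)+CL\int_I\zeta\,\big(\Lambda^2+\lambda a_{j+5}(\tau,\lambda)\big)\,d\tau.
\end{multline*}
\end{lemma}

\begin{proof}
We may assume $\lambda\le R$, since otherwise $\zeta=0$. Let $\omega$ equal $1$ on $B_{j+2}$ and be supported in $B_{j+3}$, with $|\nabla\omega|\le C/R$. Put
$$\psi=\zeta\,\omega(y)\,\Theta\big((Y-y)\cdot\mathbf n\big),\qquad \psi_1=\omega(y)\,\Theta'\big((Y-y)\cdot\mathbf n\big).$$
On $B_{j+3}$ we have
$$|\psi|\le CL\zeta,\qquad |\partial_\tau\psi-\zeta(W\cdot\mathbf n)\psi_1|\le CL|\dot\zeta|,\qquad |\nabla\psi|\le\zeta\psi_1+CL\zeta/R.$$
Integrate \eqref{flux} over $I$ and use \eqref{supE}. The term $15\lambda\zeta\mcE[\psi_1]$ is absorbed by half of $\zeta(W\cdot\mathbf n)\mcE[\psi_1]$. Hence $\int_I\zeta(W\cdot\mathbf n)\mcE[\psi_1]\,d\tau$ satisfies the stated bound. It remains to note that $\psi_1\ge(h+|Y-y|)^{-1}$ when $|Y-y|\le R$.
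\end{proof}

\section{Field Estimates along Fast Characteristics}

Next, we bound the impulse received by the fast particles, first on average and then individually. We need Serre's inequality \cite{Serre18,Serre}. Let $A$ be an integrable, compactly supported field of positive semidefinite symmetric $4\times4$ matrices on $\R^4$, whose row-wise divergence is a finite measure. Then
\begin{equation}\label{serre}
\int_{\R^4}(\det A)^{1/3}\le C\|\operatorname{Div}A\|_{\mathcal M}^{4/3}.
\end{equation}
Define $b_j(\lambda)=\lambda\Lambda^{-2}\mcA_j(\lambda)$, which vanishes for $\lambda>R$, and let
$$\lambda_*=\Lambda^{16/19},\qquad \lambda_0=\Lambda^{11/13},\qquad k(z)=(h+|z|)^{-3}\one_{\{|z|\le R\}}.$$
Note that $\|k\|_1\le CL$. Note also that, at any point of $B_N$, the particles at distance less than $h$ or greater than $R$ contribute at most $C$ to $\bar G$.

\begin{lemma}\label{Lrec}
For $\lambda\ge\lambda_*$ and $j\le N-11$,
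$$b_j(100\lambda)\le CL\,(\lambda_*/\lambda)^{19/15}\big(1+b_{j+5}(\lambda)\big)^{8/9}.$$
\end{lemma}

\begin{proof}
We may assume $\lambda\le R$. Write $b=b_{j+5}(\lambda)$ and $\mcB=\Lambda^2\lambda^{-1}(1+b)$. Let $g_1=\omega(y)\chi_1(w)g$ and $\varrho_1=\int g_1\,dw$. Here $\omega$ is a cutoff equal to $1$ on $B_{j+1}$ and supported in $B_{j+2}$, while $\chi_1$ is a cutoff equal to $0$ for $|w|\le\lambda$ and to $1$ for $|w|\ge2\lambda$. We first claim that
\begin{equation}\label{rho1}
\|\varrho_1(\tau)\|_1\le C\Lambda^2\lambda^{-2},\qquad \int_J\|\varrho_1\|_2^2\,d\tau\le C\lambda^{-1/3}\mcB^{4/3}.
\end{equation}
The first bound follows from \eqref{supE}. For the second, define $A(\lambda\tau,y)=\one_J(\tau)\int(\lambda,w)\otimes(\lambda,w)\,g_1\,dw$. In the interior of $J$ the Vlasov equation gives
$$\operatorname{Div}A=\int g\,(w\cdot\nabla_y+\tau^{-1}G\cdot\nabla_w)\big[(\lambda,w)\,\omega\chi_1\big]\,dw.$$
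Since $|w|\le R$, the integrand is at most $Cg\,(|w|+\bar G)\one_{\{|w|\ge\lambda\}}$. Including the jumps at $\tau=1,2$, we obtain $\|\operatorname{Div}A\|_{\mathcal M}\le C\lambda\mcB$. On the other hand, $\det A=\lambda^2\varrho_1^4\det S$, where $S$ is the covariance matrix of $g_1\,dw/\varrho_1$. By Chebyshev's inequality, half of this probability lies in an ellipsoid of volume $C\sqrt{\det S}$. As $g_1$ is bounded, $\det S\ge\varrho_1^2/C$. Thus \eqref{serre} gives $\lambda^{5/3}\int_J\|\varrho_1\|_2^2\,d\tau\le C(\lambda\mcB)^{4/3}$, which is the claim.

Now consider the particles $(Y,W)$ in $B_j$ with $|W|\ge100\lambda$, whose density is at most $\varrho_1$. We split $\mcA_j(100\lambda)=I_1+I_2+I_3$ according to the particle $(y',w')$ that generates the field, and write $z=Y-y'$.

Let $I_1$ come from $|z|<h$ or $|z|>R$. Then $I_1\le C\Lambda^2\lambda^{-2}$.

Let $I_2$ come from $h\le|z|\le R$ and $|w'|>2\lambda$. The Hardy--Littlewood--Sobolev inequality and \eqref{rho1} give
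$$I_2\le C\int_J\|\varrho_1\|_{3/2}^2\,d\tau\le C\int_J\|\varrho_1\|_1^{2/3}\|\varrho_1\|_2^{4/3}\,d\tau\le C\Lambda^{4/3}\lambda^{-14/9}\mcB^{8/9}.$$

Let $I_3$ come from $h\le|z|\le R$ and $|w'|\le2\lambda$. By the Cauchy--Schwarz inequality $I_3^2\le CI_4I_5$, where $I_4$ and $I_5$ are the integrals of $|w'|^2/(h+|z|)$ and $|w'|^{-2}k(z)$ over the same times and pairs. To bound $I_4$, note that $W\cdot\mathbf n\ge50\lambda$ for one of the six coordinate directions $\mathbf n$. For each direction, apply Lemma \ref{Lpass} on $J$ with $\zeta=\zeta_0(W\cdot\mathbf n/\lambda)$, where $\zeta_0$ rises linearly from $0$ at $30$ to $1$ at $50$. Then integrate over all particles that meet $B_j$. Since $\int\zeta\dm\le C\Lambda^2\lambda^{-2}$ and $\int_J\int|\dot\zeta|\dm\,d\tau\le\lambda^{-1}\mcA_{j+1}(\lambda)$, we find
$$I_4\le CL\Lambda^2\lambda^{-2}\mcB.$$
By \eqref{interp1}, Young's inequality, \eqref{supE} and \eqref{rho1},
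$$I_5\le CL\int_J\|\varrho_1\|_{5/4}\|\varrho\|_{L^{5/3}(B_{j+1})}^{1/3}\,d\tau\le CL\Lambda^{2/5}\int_J\|\varrho_1\|_1^{3/5}\|\varrho_1\|_2^{2/5}\,d\tau\le CL\Lambda^{8/5}\lambda^{-19/15}\mcB^{4/15}.$$

Multiplying the three bounds by $\lambda\Lambda^{-2}$ yields
$$b_j(100\lambda)\le\frac C\lambda+C\Big(\frac{\Lambda^{10/13}}\lambda\Big)^{13/9}(1+b)^{8/9}+CL\Big(\frac{\lambda_*}\lambda\Big)^{19/15}(1+b)^{19/30}.$$
The lemma follows because $\Lambda^{10/13}\le\lambda_*\le\lambda\le\Lambda^3$.
\end{proof}

\begin{lemma}\label{Lavg}
We have
$$\int_J\int_{B_{20}}\!\int_{|w|\ge\lambda_0}|w|^2\,\bar G\,g\,dw\,dy\,d\tau\le\Lambda^2\lambda_0.$$
\end{lemma}

\begin{proof}
For $0\le i\le100$, let $\bar b_i$ be the supremum of $b_{525-5i}(\lambda)$ over $\lambda\ge100^{i-101}\lambda_0$. Since $\bar G\le CR^4$ on $B_{525}$, we have $\bar b_0\le C R^5\le\Lambda^{16}$. Also $(\lambda_*/\lambda_0)^{19/15}=\Lambda^{-1/195}$, so Lemma \ref{Lrec} gives $\bar b_{i+1}\le\Lambda^{-1/200}(1+\bar b_i)^{8/9}$. By induction, $1+\bar b_i\le2\Lambda^{16(8/9)^i}$. As $16(8/9)^{100}<1/400$, the last step gives $\bar b_{100}\le1$. Applying Lemma \ref{Lrec} once more, we obtain $b_{20}(\lambda)\le CL(\lambda_*/\lambda)^{19/15}$ for $\lambda\ge\lambda_0$. The integral in question is therefore at most
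$$4\Lambda^2\sum_{i\ge0}2^i\lambda_0\,b_{20}(2^i\lambda_0)\le CL\Lambda^{-1/195}\Lambda^2\lambda_0\le\Lambda^2\lambda_0.\qedhere$$
\end{proof}

\begin{lemma}\label{Lsingle}
Let $H=(|w|-\lambda_0)_+^3$, and assume $\int_{B_{10}}\int Hg\,dw\,dy\le L^2\Lambda^2\lambda_0$ for all $\tau\in J$. If $\kappa\ge\Lambda^{0.949}$, then the speed of a particle that meets $B_1$ cannot take both of the values $\kappa$ and $\frac54\kappa$ during $J$.
\end{lemma}

\begin{proof}
Suppose that it does for the particle $(Y,W)$. Then $\kappa\le R$, and there is an interval $I=[\tau_1,\tau_2]$ such that
$$\kappa\le|W|\le\tfrac54\kappa\ \text{ on }I,\qquad \int_I|G(\tau,Y)|\,d\tau=\kappa/4.$$
We estimate this integral. Let $z=y'-Y$ and $u=w'-W$. As before, we need only consider $h\le|z|\le R$.

First take $|w'|\le2\lambda_0$. With $\mathbf n=W(\tau_1)/|W(\tau_1)|$ we have $W\cdot\mathbf n\ge\frac34\kappa\ge30\lambda_0$ on $I$. Lemma \ref{Lavg} gives $\lambda_0\mcA_6(\lambda_0)\le\Lambda^2$. So Lemma \ref{Lpass} with $\zeta=1$ bounds the integral of $|w'|^2/(h+|z|)$ by $CL\Lambda^2/\kappa$. The integral of $|w'|^{-2}k(z)$ is at most $CL\lambda_0$. By the Cauchy--Schwarz inequality, these particles contribute at most $CL(\Lambda^2\lambda_0/\kappa)^{1/2}$.

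For $|w'|>2\lambda_0$, let $\mcY$ be the set of particles that meet $B_3$ during $J$, and consider
$$\Gamma(\tau)=\int_\mcY H(w')\sum_{i=1}^3\frac{u_i\,\Theta(z_i)}{\kappa+|u|}\dm',\qquad |\Gamma|\le CL^3\Lambda^2\lambda_0.$$
Since $\dot z=u$ and $|w'|\le C(\kappa+|u|)$, we have
$$\dot\Gamma\ge\int_\mcY\frac{H(w')|u|^2}{(\kappa+|u|)(h+|z|)}\dm'-CL\int_\mcY\Big(\one_{\{|w'|\ge\lambda_0\}}|w'|^2\bar G(y')+H(w')\frac{|G(Y)|}\kappa\Big)\dm'.$$
By Lemma \ref{Lavg} and the hypothesis, the first term on the right has integral at most $CL^3\Lambda^2\lambda_0$ over $I$. The complementary factor in the Cauchy--Schwarz inequality is at most
$$C\|k\|_1\sup_{\tau\in I}\int_{|w'|>2\lambda_0}\frac{\kappa+|u|}{|w'|^3|u|^2}\,dw'\le\frac{CL^2}\kappa.$$
Indeed, the region $|w'|\le\kappa/2$ contributes $CL/\kappa$ to the last integral. In the remaining region $\kappa+|u|\le C|w'|$, and it contributes $C/\kappa$.

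Therefore $\kappa/4\le C+CL^{5/2}(\Lambda^2\lambda_0/\kappa)^{1/2}$, so that $\kappa^3\le CL^5\Lambda^{37/13}$. This is impossible for large $\Lambda$, because $37/39<0.949$.
\end{proof}

\section{Asymptotics of the Velocity Support}

We now return to the variables $(s,q,p)$ and combine the estimates on successive intervals $J_n$. The next lemma will be used both on the whole support and on small balls.

\begin{lemma}\label{Ldyadic}
Let $\xi_0\in\R^3$, and suppose that for all $n\ge n_0$:
\begin{enumerate}
\item $(\sigma^{-2/3}r_n,\Lambda_n)$ is admissible on $J_n$, and $2^{n/20}\le\Lambda_n\le\Lambda_{n+1}$;
\item the set $\mcY_n$ of particles that meet $B(\xi_0,10r_n)$ during $J_n$ stays in $B(\xi_0,20r_i)$ during $J_i$, for $n_0\le i\le n$.
\end{enumerate}
Put $\pi_n=\sigma^{-1/3}\Lambda_n^{11/13}$. Then for $n\ge n_0$ and $s\in J_n$,
\begin{equation}\label{third}
\int_{\mcY_n}\big(|\mcP(s)|-\pi_n\big)_+^3\,dm\le Cn\Lambda_n^{37/13}.
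\end{equation}
Moreover, any particle that meets $B(\xi_0,r_i)$ during $J_i$ for every $i\ge n_0$ satisfies
$$|\mcP(s)|\le C\sigma^{-1/3}\Lambda_n^{0.949}.$$
The constants depend only on $f_0$ and $n_0$.
\end{lemma}

\begin{proof}
By \eqref{rough} we may enlarge $n_0$, so that the preceding lemmas apply for all $n\ge n_0$. The rescaling preserves the third moment, since $|w|^3\dm=|p|^3\,dm$, and $\pi_i\le\pi_n$ for $i\le n$. Hence, by Lemma \ref{Lavg}, the left side of \eqref{third} changes by at most $3\Lambda_i^{37/13}$ on each $J_i$ with $n_0\le i\le n$. This proves \eqref{third}.

Since $n\le C\ln\Lambda_n$, the hypothesis of Lemma \ref{Lsingle} holds on $J_n$ for $n\ge n_1$, where $n_1$ depends only on $f_0$ and $n_0$. Let $K_n=C_0\sigma^{-1/3}\Lambda_n^{0.949}$, with $C_0\ge2$ so large that $|\mcP|\le K_n$ on $J_n$ for $n_0\le n\le n_1$. Note that $K_{n-1}\le2^{-1/3}K_n\le\frac45K_n$. If $n>n_1$ and $|\mcP(2\sigma)|\le K_{n-1}$, then Lemma \ref{Lsingle} with $\kappa=\frac45\sigma^{1/3}K_n$ shows that $|\mcP|$ does not reach $K_n$ on $J_n$. The result follows by induction.
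\end{proof}

\begin{lemma}\label{Lglobal}
Every particle has a limit $\xi=\mcQ(0)$, which is continuous in the initial point, and for $0<s\le1$
\begin{equation}\label{global}
s|\mcP(s)|+|\mcQ(s)-\xi|\le Cs^{1/30},\qquad \iint|p|^3\gamma\,dq\,dp\le Cs^{-19/10}.
\end{equation}
\end{lemma}

\begin{proof}
Take $\xi_0=0$ and $r_n=\Lambda_n=C_1\sigma^{-2/3}$ with $C_1$ large. By \eqref{rough}, $B(0,r_n)$ contains every particle during $J_n$, and (H1) holds. Condition (H2) follows from the bound on the total mass, and (H3) from \eqref{nun}. Lemma \ref{Ldyadic} gives $s|\mcP(s)|\le Cs^{0.034}$, and we integrate $d\mcQ/ds=\mcP$. The convergence is uniform, so $\xi$ is continuous. Finally, \eqref{IR} and \eqref{third} bound the third moment on $J_n$ by $C\pi_n\sigma^{-1}+Cn\Lambda_n^{37/13}\le Cn\sigma^{-74/39}$, and $74/39<19/10$.
\end{proof}

By \eqref{char}, $\xi=\mcV_\infty$. By \eqref{IR} and Fatou's lemma, $\mu_\infty$ has finite Coulomb energy.

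\section{Estimates on the Exceptional Set}\label{exceptional}

We call $\xi_0\in\R^3$ \emph{regular} if there are $r,A>0$ such that every particle with $|\xi-\xi_0|\le r$ satisfies $|\mcP(s)|\le As^{-1/5}$ on $(0,1]$. Let $\Sigma$ be the set of points that are not regular. It is closed and lies in the range of $\xi$, so it is compact. The point of this definition is that such particles generate a bounded field.

\begin{lemma}\label{Lgood}
Let $0\le s\le1$, and let $\mcY$ be a set of particles with $|\mcP(s')|\le A(s')^{-1/5}$ for $s<s'\le1$. At time $s$, the mass of $\mcY$ in any ball of radius $\ell$ is at most $C_A\ell^{9/4}$. Consequently, $\int_\mcY|q-\mcQ(s)|^{-2}\,dm\le C_A$ for all $q$.
\end{lemma}

\begin{proof}
We may assume $\ell\le1$. At the time $s'=\max(s,\ell^{5/4})$, the particles in question lie in a ball of radius $C_A\ell$ and have $|\mcP|\le A\ell^{-1/4}$. As $\gamma$ is bounded, their mass is at most $C_A\ell^{3-3/4}$. The last claim follows by summing over dyadic shells.
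\end{proof}

For the rest of this section, fix
$$d=1.99,\qquad \vartheta=\frac{19d}{40},\qquad \beta=0.605,\qquad \beta_*=\frac1{30(1-\vartheta)}.$$
Then $\beta<\beta_*<0.609$. The measure $\nu=\mu_\infty+\sum_nn^{-2}\nu_n$ is finite. We call $\xi_0$ \emph{typical} if
$$\sup_{\ell>0}\ell^{-d}\,\nu(B(\xi_0,\ell))<\infty.$$
By the standard density theorem \cite[Theorem 6.9]{Mattila}, the points that are not typical form a set of $d$-dimensional Hausdorff measure zero. We will show that typical points are regular. Fix a typical $\xi_0$, allow constants to depend on it, and write $D=|\xi-\xi_0|$ for each particle.

\begin{lemma}\label{Llocal}
For $\alpha=\beta$, every particle satisfies
\begin{equation}\label{Salpha}
s|\mcP(s)|+|\mcQ(s)-\xi|\le Cs^{1/30}(s^\alpha+D)^\vartheta,\qquad 0<s\le1.
\end{equation}
\end{lemma}

\begin{proof}
For $\alpha=0$ this follows from \eqref{global}. We show that \eqref{Salpha} for some $\alpha\in[0,\beta_*)$ implies \eqref{Salpha} for $\alpha'=\frac1{30}+\vartheta\alpha$. The iterates increase to $\beta_*$, so finitely many steps suffice.

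By Young's inequality and $\alpha'<\beta_*$, the right side of \eqref{Salpha} is at most $D/(4N)+C_1s^{\alpha'}$ for some $C_1\ge1$. Fix $r\in[0,\sup D]$, and put
$$r_n=2r+8C_1\sigma^{\alpha'},\qquad \Lambda_n=n^2\sigma^{-2/3}r_n^{d/2}.$$
Then on $J_n$
\begin{equation}\label{travel}
s|\mcP|+|\mcQ-\xi|\le\frac D{4N}+\frac{r_n}4.
\end{equation}
In particular, if $\ell\ge r_n$, a particle that meets $B(\xi_0,\ell)$ during $J_n$ has $D\le\frac43\ell$. We check the hypotheses of Lemma \ref{Ldyadic} for $n\ge n_0$, with $n_0$ independent of $r$.

Taking $\ell=Nr_n$ in this observation and using \eqref{travel} gives (H1). The mass in $B(\xi_0,\ell)$ during $J_n$ is at most $\mu_\infty(B(\xi_0,2\ell))\le C\ell^d$ for $\ell\ge r_n$. So the integral in (H2) is at most $C\sigma^{1/3}r_n^{d-2}\le1$. Condition (H3) follows from \eqref{nun} and $\nu_n\le n^2\nu$. Since $\frac23-\frac d2\alpha'>\frac1{20}$, the sequence $\Lambda_n$ increases and exceeds $2^{n/20}$. Also $1\le\sigma^{-2/3}r_n\le C\Lambda_n\le\Lambda_n^3$. Finally, particles in $\mcY_n$ have $D\le14r_n$, so by \eqref{travel} they stay in $B(\xi_0,15r_i)$ during $J_i$ for $i\le n$.

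By \eqref{travel}, a particle with $D=r$ lies in $B(\xi_0,r_i)$ during every $J_i$. For $s\in J_n$, Lemma \ref{Ldyadic} therefore gives
$$s|\mcP(s)|\le C\sigma^{2/3}\Lambda_n^{0.949}\le C\sigma^{2/3}\big(\sigma^{-2/3}r_n^{d/2}\big)^{19/20}\le Cs^{1/30}(s^{\alpha'}+D)^\vartheta.$$
The bound on $|\mcQ(s)-\xi|$ follows by integration.
\end{proof}

At this scale an elementary field estimate takes over.

\begin{lemma}\label{Lshrink}
There is $A\ge1$ such that $|\mcP(s)|\le As^{-1/5}$ whenever $D\le2s^\beta$.
\end{lemma}

\begin{proof}
Lemma \ref{Llocal} and Young's inequality give $s|\mcP|+|\mcQ-\xi|\le\frac12D+Cs^\beta$. Hence, for $\ell\ge s^\beta$, the particles in $B(\xi_0,\ell)$ at time $s$ have $D\le C\ell$ and total mass at most $C\ell^d$.

Let $U(a)$ be the following statement: for every $K$ there is $C$ such that $|\mcP(s)|\le Cs^{-a}$ whenever $D\le Ks^\beta$. We have just seen that $U(1-\beta)$ holds. Assume $U(a)$ with $\frac15\le a\le1-\beta$, and consider a particle with $D\le Ks^\beta$. Within distance $s^\beta$ of $\mcQ(s)$, the density is at most $Cs^{-3a}$ and the mass is at most $Cs^{\beta d}$. Using \eqref{interp2} for this part and dyadic shells for the rest, we find
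$$|F(s,\mcQ(s))|\le Cs^{-2a+\beta d/3}+Cs^{-\beta(2-d)}.$$
The condition $D\le Ks^\beta$ persists as $s$ increases, so we may integrate \eqref{char} over $[s,1]$. Since $\beta d/3>1-\beta+0.006$, this gives $U(\max\{a-0.006,\frac15\})$. After finitely many steps we reach $U(\frac15)$.
\end{proof}

Lemma \ref{Lshrink} concerns a neighborhood that shrinks with time. The last step shows that the surrounding plasma cannot penetrate a fixed one.

\begin{lemma}\label{Lreg}
Every typical point is regular. Hence $\Sigma$ has Hausdorff dimension at most $1.99$.
\end{lemma}

\begin{proof}
Let $s_0=2^{-n_0}$ be small; the constants below do not depend on it. Put
$$r=s_0^\beta,\qquad \ell_n=\frac r{2000}\,2^{-(n-n_0)/30},\qquad r_{n_0}=2r,\qquad r_{n+1}=r_n-31\ell_n.$$
Then $r_n\ge r$ for all $n\ge n_0$. We prove by induction that
\begin{equation}\label{ind}
|\mcP(s)|\le As^{-1/5}\qquad\text{whenever }D\le r_n\text{ and }2^{-n}\le s\le1.
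\end{equation}
For $n=n_0$ this is Lemma \ref{Lshrink}. Assume \eqref{ind} for some $n$. Let $I=[2^{-n-1},2^{-n}]$, and let $Z_j=\{D\le r_n-j\ell_n\}$ for $0\le j\le31$.

For $s\in I$, Lemma \ref{Llocal} gives
$$|\mcQ(s)-\xi|\le Cs^{1/30}r^{\vartheta-1}(r+D)\le Cs_0^c\,2^{-(n-n_0)/30}(r+D),\qquad c=\tfrac1{30}-\beta(1-\vartheta)>0.$$
If $s_0$ is small, a particle in $Z_{j+1}$ and a primed particle outside $Z_j$ therefore remain at distance at least $\frac12(D'-D)\ge\frac12\ell_n$ during $I$. Because $\xi_0$ is typical, the particles outside $Z_j$ exert on those in $Z_{j+1}$ a field of size at most
$$Cr^d\ell_n^{-2}+Cr^{d-2}\le C2^{n/15}.$$

Call a particle \emph{good} at time $s$ if $|\mcP(s')|\le2A(s')^{-1/5}$ on $[s,1]$, and \emph{bad} otherwise. By Lemma \ref{Lgood}, the good particles generate a bounded field. Let $\bar F_j(s,q)$ be the integral of $|q-\mcQ(s)|^{-2}$ over the particles of $Z_j$ that are bad at time $s$. For particles in $Z_{j+1}$ and $s\in I$, we have shown
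\begin{equation}\label{split}
|F(s,\mcQ)|\le C2^{n/15}+\bar F_j(s,\mcQ).
\end{equation}
Let $m_j$ be the mass of the particles in $Z_j$ that are bad at time $2^{-n-1}$. If a particle of $Z_{j+1}$ turns bad during $I$, then $|\mcP|$ grows by at least $2^{n/5}$ while it is still good. By \eqref{split}, the integral of $\bar F_j(s,\mcQ)/s$ over that time is at least $\frac122^{n/5}$. Integrate over all such particles, and exchange the two particle integrals. Lemma \ref{Lgood} then gives
$$\tfrac12\,2^{n/5}m_{j+1}\le\int_I\int_{Z_j\cap\,\mathrm{bad}}\int_{\mathrm{good}}\frac{dm\,dm'}{|\mcQ-\mcQ'|^2}\,\frac{ds}s\le Cm_j.$$
Thus $m_{30}\le C2^{-6n}$. Since $\|\mu(s)\|_\infty\le C2^{3n}$ on $I$ by \eqref{global}, inequality \eqref{interp2} yields $\bar F_{30}\le C$.

For particles in $Z_{31}$, \eqref{split} now gives $|F(s,\mcQ)|\le C2^{n/15}\le\frac15As^{-1/5}$ on $I$, provided $n_0$ is large. Integrating \eqref{char} proves \eqref{ind} for $n+1$. Since $r_n\ge r$, the point $\xi_0$ is regular.
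\end{proof}

\section{Limiting Behavior of the Field and Particle Distribution}\label{limits}

Near a regular point, the bound $|\mcP|\le As^{-1/5}$ improves to an exact asymptotic formula. Recall that $\Omega=\R^3\setminus\Sigma$.

\begin{lemma}\label{Lfield}
Every point of $\Omega$ has a neighborhood $\mathcal U$ such that, for small $s$ and $q,q'\in\mathcal U$,
\begin{gather}
|F(s,q)-E_\infty(q')|\le C\big(s^{1/30}+|q-q'|^{1/4}\big),\label{holder}\\
|F(s,q)-F(s,q')|\le C|q-q'|\ln\frac1{|q-q'|}.\label{loglip}
\end{gather}
There is a continuous function $\eta$ of the particle such that, for $\xi\in\mathcal U$,
\begin{equation}\label{Pasym}
\mcP(s)=\eta+E_\infty(\xi)\ln s+\mathcal O(s^{1/30}).
\end{equation}
The map $\Psi=(\eta,\xi)$ is injective on the set of particles with $\xi\in\Omega$.
\end{lemma}

\begin{proof}
Let $\xi_0$ be regular with radius $r$, and let $q,q'\in B(\xi_0,r/2)$. With $K(z)=z/|z|^3$,
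$$F(s,q)-E_\infty(q')=\int\big(K(q-\mcQ(s))-K(q'-\xi)\big)\,dm.$$
By \eqref{global}, for small $s$ the particles with $|\xi-\xi_0|>r$ contribute at most $C(s^{1/30}+|q-q'|)$. For the others, the two arguments of $K$ differ by at most $\ell=|q-q'|+Cs^{4/5}$. By Lemma \ref{Lgood} at the times $s$ and $0$, those with $|q'-\xi|\le2\ell$ contribute at most $C\ell^{1/4}$. The rest contribute at most $C\ell\int_{|q'-\xi|>2\ell}|q'-\xi|^{-3}\,dm\le C\ell^{1/4}$. This proves \eqref{holder}, and letting $s\to0$ shows that $E_\infty$ is locally H\"older continuous.

For particles with $\xi\in B(\xi_0,r/4)$ we now have $d\mcP/ds=E_\infty(\xi)/s+\mathcal O(s^{-29/30})$, which gives \eqref{Pasym}. The function $\eta$ is continuous, being a uniform limit of continuous functions. It follows that for small $s$ and $q\in B(\xi_0,r/8)$,
\begin{equation}\label{psupp}
\gamma(s,q,p)\ne0\quad\Longrightarrow\quad|p-E_\infty(q)\ln s|\le C.
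\end{equation}
Hence $\mu\le C$ there, and \eqref{loglip} on a smaller ball is the usual log-Lipschitz estimate.

Finally, suppose two particles have the same $(\eta,\xi)$ with $\xi\in\Omega$. Let $\delta(s)$ be the supremum over $(0,s]$ of the difference of their momenta $\mcP$. Then $\delta(0+)=0$, and their positions differ by at most $s\delta(s)$. By \eqref{char} and \eqref{loglip}, for small $s$
$$\delta(s)\le C\int_0^s\ln\frac1{s'}\cdot\delta(s')\ln\frac1{\delta(s')}\,ds'.$$
Osgood's lemma gives $\delta=0$ near $s=0$, so the two particles coincide.
\end{proof}

Define $f_\infty$ on $\R^3\times\Omega$ by $f_\infty=f_0\circ\Psi^{-1}$ on the range of $\Psi$, and $f_\infty=0$ elsewhere.

\begin{lemma}\label{Lscatter}
The function $f_\infty$ is continuous, and $f^\sharp(t)\to f_\infty$ uniformly on $\R^3\times\mathcal K$ for every compact $\mathcal K\subset\Omega$. For large $t$, the restrictions of all these functions to $\R^3\times\mathcal K$ are supported in a fixed bounded set.
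\end{lemma}

\begin{proof}
Label the particles by their initial points $z$, and let
$$\Psi_t(z)=\big(\mcX(t)-t\mcV(t)+E_\infty(\mcV(t))\ln t,\ \mcV(t)\big),\qquad\text{so that}\quad f^\sharp(t,\Psi_t(z))=f_0(z).$$
By \eqref{global}, \eqref{Pasym} and the H\"older continuity of $E_\infty$, we have $\Psi_t\to\Psi$ uniformly when $\xi$ ranges over a compact subset of $\Omega$. This gives the claim about supports. The other two claims follow if we show that $f^\sharp(t_i,\zeta_i)\to f_\infty(\zeta)$ whenever $t_i\to\infty$ and $\zeta_i\to\zeta\in\R^3\times\Omega$. Passing to subsequences, we need only consider two cases.

If $f^\sharp(t_i,\zeta_i)>0$ for all $i$, then $\zeta_i=\Psi_{t_i}(z_i)$, and we may assume $z_i\to z$. Then $\zeta=\Psi(z)$, and $f^\sharp(t_i,\zeta_i)=f_0(z_i)\to f_0(z)=f_\infty(\zeta)$.

If $f^\sharp(t_i,\zeta_i)=0$ for all $i$, suppose that $f_\infty(\zeta)>0$. Then $\zeta=\Psi(z)$, and on some closed ball $B$ centered at $z$ we have $f_0>0$ and $\xi\in\Omega$. Since $\Psi$ is continuous and injective on $B$, its Brouwer degree at $\zeta$ is not zero. Thus $\zeta_i\in\Psi_{t_i}(B)$ for large $i$, which is a contradiction.
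\end{proof}

\section{Estimates for Axisymmetric Plasmas}

Under axial symmetry, the angular momentum confines one component of $p$, and the field estimate becomes linear in the remaining two.

\begin{lemma}\label{Laxi}
If $f_0$ is axisymmetric, then every point off the axis is regular.
\end{lemma}

\begin{proof}
By uniqueness the solution is axisymmetric. So $(\mcQ\times\mcP)_3=-(\mcX\times\mcV)_3$ is conserved, and it is bounded over all particles. Let $\xi_0$ lie at distance $r_0>0$ from the axis, and let $\mathcal C$ be its orbit under the rotations. For $0<\delta\le\min\{1,r_0/10\}$, define
$$\omega=\big(\delta-\operatorname{dist}(\xi,\mathcal C)\big)_+,\qquad m_\delta=m(\{\omega>0\}),\qquad \Pi(s)=1+\sup_{\text{particles}}\ \sup_{s\le s'\le1}\omega^{30}|\mcP(s')|.$$
A measure of finite Coulomb energy gives no mass to a set of finite length \cite[Theorem 8.7]{Mattila}. Hence $m_\delta\to\mu_\infty(\mathcal C)=0$ as $\delta\to0$. The constants below do not depend on $\delta$.

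Let $C_1\ge1$ be the constant in \eqref{global}, and fix a particle with $\omega>0$. As long as $C_1s^{1/30}\ge\omega/8$, we have $\omega^{30}|\mcP(s)|\le C$ by \eqref{global}. For smaller $s$, every primed particle within distance $\omega/4$ of $\mcQ(s)$ has $\omega'\ge\omega/2$, and thus $|\mcP'|\le C\omega^{-30}\Pi$. It is also at distance at least $r_0/2$ from the axis, so the azimuthal component of $\mcP'$ is bounded. The density in this ball is therefore at most $C\omega^{-60}\Pi^2$.

By symmetry, the mass in $B(\mcQ(s),\ell)$ is also at most $C\ell m_\delta$ for $\ell\le\omega/4$. Indeed, this ball has at least $(C\ell)^{-1}$ disjoint rotated copies, and they contain only particles with $\omega'>0$. Summing over dyadic $\ell$, we obtain
$$|F(s,\mcQ(s))|\le C\sum_\ell\min\big\{\ell\omega^{-60}\Pi^2,\ \ell^{-1}m_\delta\big\}+C\omega^{-2}\le\omega^{-30}\big(C_2\sqrt{m_\delta}\,\Pi+C\big).$$
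Hence $\Pi(s)\le C+\int_s^1(C_2\sqrt{m_\delta}\,\Pi+C)\,ds'/s'$. Choose $\delta$ so that $C_2\sqrt{m_\delta}\le\frac1{10}$. Gronwall's inequality gives $\Pi(s)\le Cs^{-1/5}$, and $\omega\ge\delta/2$ when $|\xi-\xi_0|\le\delta/2$.
\end{proof}

\section{Proof of Theorems \ref{T1}, \ref{T2}, and \ref{T3}}

It remains to translate the lemmas back into the original variables.

\begin{proof}[Proof of Theorem \ref{T1}]
Since $v-x/t=-sp$, the statements about velocities follow from Lemma \ref{Lglobal}. At each $x$, the velocity support lies in a ball of radius $Ct^{-1/30}$, so $\|\rho(t)\|_\infty\le Ct^{-1/10}$. By \eqref{interp1} and \eqref{global},
$$\|\rho(t)\|_2^2\le C\iint\Big|v-\frac xt\Big|^3f\,dx\,dv\le Ct^{-11/10}.$$
Then \eqref{interp2} gives $\|E(t)\|_\infty\le Ct^{-11/30-1/30}=Ct^{-2/5}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Lemma \ref{Lreg} bounds the dimension of $\Sigma$. The limit of the field is \eqref{holder}, and the limit of $f^\sharp$ is Lemma \ref{Lscatter}. The expansions of $\mcX=t\mcQ$ and $\mcV=\mcQ-s\mcP$ follow from \eqref{Pasym} by integration.

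Put $\rho_\infty(v)=\int f_\infty(x,v)\,dx$. Then $\int f\,dx=\int f^\sharp\,dx\to\rho_\infty$ locally uniformly on $\Omega$. Since $\int f\,dx$ also converges weakly to $\mu_\infty$, the function $\rho_\infty$ is the density of $\mu_\infty$ on $\Omega$. For $q$ in a compact subset of $\Omega$ and large $t$, \eqref{psupp} gives
$$t^3\rho(t,tq)=\int_{|p+E_\infty(q)\ln t|\le C}f^\sharp\big(t,\,p+E_\infty(q-sp)\ln t,\,q-sp\big)\,dp.$$
With $x=p+E_\infty(q)\ln t$, the arguments of $f^\sharp(t)$ are $(x+o(1),q+o(1))$, uniformly. So the integral converges uniformly to $\rho_\infty(q)$.

As $\Sigma$ is a null set, $\mu_\infty$ is absolutely continuous exactly when $\mu_\infty(\Sigma)=0$. In that case $f_\infty$ and $f^\sharp(t)$ have the same mass, and $f^\sharp(t)\to f_\infty$ almost everywhere. Scheff\'e's lemma gives convergence in $L^1$, and the bound $f^\sharp\le\|f_0\|_\infty$ extends it to $L^p$.
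\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By Lemma \ref{Laxi}, $\Sigma$ is a compact subset of the axis. Since $\mu_\infty$ has finite Coulomb energy, $\mu_\infty(\Sigma)=0$, and Theorem \ref{T2} gives the convergence and the equality of masses. The velocities converge uniformly and the potential energy tends to zero by \eqref{IR}, so the total energy equals $\frac12\int|v|^2\,d\mu_\infty=\frac12\iint|v|^2f_\infty\,dx\,dv$. Lastly, $(E_\infty(v)\times v)_3=0$ by symmetry. So $x_1v_2-x_2v_1$ has the same distribution under $f^\sharp(t)$ as under $f(t)$, and hence as under $f_0$. This property passes to the $L^1$ limit.
\end{proof}

\end{document}
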